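\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand\Mor{\operatorname{Mor}}
\newcommand\Sec{\operatorname{Sec}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\Ch{\operatorname{Ch}}
\newcommand\kk{\mathbf{k}}
\newcommand\PP{\mathbb{P}}
\newcommand\cO{\mathcal{O}}
\newcommand\cE{\mathcal{E}}
\newcommand\cX{\mathcal{X}}
\newcommand\cZ{\mathcal{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Maps from a curve to a complete intersection]{Moduli of maps from a curve of arbitrary genus to a smooth complete intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the question of whether the scheme $\Mor_e(C,X)$ of maps of large degree $e$ from a curve $C$ to an arbitrary smooth complete intersection $X\subset\PP^n$ is irreducible. For hypersurfaces of degree $d$, with $n$ exponentially large in $d$, this was shown by Browning and Vishe (2017) in genus $0$ and by Hase-Liu (2024) in any genus. We prove, in characteristic $0$, that $\Mor_e(C,X)$ is irreducible, normal and of the expected dimension for $n\ge 2d$, and more generally for $n\ge 2(d_1+\dots+d_r)-r+1$ when $X$ has type $(d_1,\dots,d_r)$. In every positive genus this range is optimal. The result extends to sections of fibrations in complete intersections.

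Bibliography: 16 items.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $C$ be a smooth connected projective curve of genus $g$ over an algebraically closed field of characteristic $0$. Let $X\subset\PP^n$ be a smooth complete intersection of \emph{type} $(d_1,\dots,d_r)$, that is, of $r\ge1$ hypersurfaces of degrees $d_s\ge2$. Put
\begin{equation}\label{numbers}
d=d_1+\dots+d_r,\qquad m=n-r,\qquad \iota=n+1-d,
\end{equation}
so that $\dim X=m$ and $\omega_X=\cO_X(-\iota)$. The morphisms $C\to X$ of degree $e$ form a quasiprojective scheme $\Mor_e(C,X)$. Each of its components has dimension at least
\begin{equation}\label{expdim}
\iota e+m(1-g),
\end{equation}
and this number is called the \emph{expected dimension}.

Our problem is to find all $n$ and $(d_1,\dots,d_r)$ for which $\Mor_e(C,X)$ is irreducible of the expected dimension for \emph{every} smooth $X$ and all large $e$. It belongs to the circle of questions known as the geometric Manin conjecture \cite{LT}, \cite{LRT}.

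In genus $0$, general hypersurfaces were treated in \cite{HRS} and \cite{RY}, and all smooth cubics in \cite{CS}. For arbitrary smooth hypersurfaces, Beheshti and Riedl \cite{BR} proved irreducibility in genus $0$ when $d\le(e+n)/(e+1)$, a condition which bounds $e$. Unbounded degrees were reached by the circle method, for $n$ exponentially large in the degrees of the equations: see \cite{BV} and \cite{BVY} for genus $0$, and \cite{HL} for hypersurfaces and any genus. A bound linear in $d$ was obtained in \cite{Sa} for the related counting problem on Fermat hypersurfaces. For general Fano fibrations, large families of non-free sections are described in \cite{LRT} in terms of the Fujita invariant, and for rationally simply connected fibres a distinguished sequence of components is constructed in \cite{dJHS}. The last two results do not assert that there is only one component.

The following theorem solves the problem in every positive genus.

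\begin{theorem}\label{main}
(i) Let $n\ge2d-r+1$. For every smooth complete intersection $X\subset\PP^n$ of type $(d_1,\dots,d_r)$, every curve $C$ of genus $g\ge0$ and every
$$
e\ge13(n+1)(dg+3),
$$
the scheme $\Mor_e(C,X)$ is an irreducible normal local complete intersection of dimension \eqref{expdim}. Its singular locus has codimension at least $\frac{e}{12(n+1)}-dg-1$.

(ii) Let $r+2\le n\le2d-r$. There is a smooth complete intersection $X\subset\PP^n$ of type $(d_1,\dots,d_r)$ such that, for every curve $C$ of genus $g\ge1$ and every $e\ge2g$, the scheme $\Mor_e(C,X)$ is reducible or has dimension greater than \eqref{expdim}.
\end{theorem}

Thus the exact range is $n\ge2d$ for hypersurfaces and $n\ge3r+1$ for intersections of $r$ quadrics.

We prove part (i) for varieties which may vary over $C$. Let $\cE$ be a vector bundle of rank $n+1$ and $A_1,\dots,A_r$ line bundles on $C$, and let
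\begin{equation}\label{forms}
F_s\in H^0(S^{d_s}\cE^\vee\otimes A_s),\qquad s=1,\dots,r.
\end{equation}
Let $\cX$ be the zero scheme of these forms in the bundle $P(\cE)$ of lines in $\cE$. If $\cX$ is smooth of pure dimension $m+1$, we call $\pi:\cX\to C$ a \emph{fibration of type} $(d_1,\dots,d_r)$. Singular fibres are allowed. A section of $\pi$ is given by a line subbundle $L^{-1}\subset\cE$. The sections with $\deg L=e$ form a scheme $\Sec_e(\cX)$, and the class of $L$ defines the Abel map $\Sec_e(\cX)\to\Pic^e(C)$.

\begin{theorem}\label{fibr}
Let $\cX\to C$ be a fibration of type $(d_1,\dots,d_r)$ with $n\ge2d-r+1$. For all sufficiently large $e$, the scheme $\Sec_e(\cX)$ is an irreducible normal local complete intersection of dimension
$$
\iota e+m(1-g)+\deg\cE-\sum\deg A_s,
$$
and its singular locus has codimension at least $\frac e{12(n+1)}-O(1)$. The Abel map is flat and surjective, and all its fibres are irreducible and normal.
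\end{theorem}

The paper is arranged in the following way. In section \ref{general} we describe the fibres of the Abel map by affine cones $Z_L$. In section \ref{reduction} we formulate an estimate for families of formal solutions of the equations of $X$, Theorem \ref{local}, and deduce both main theorems from it. The next three sections contain the proof of this estimate.

In section \ref{corr} we bound the dimension of a subvariety of $X\times X$ on which all polars of the equations vanish. The bound extends the inequality by which Yu \cite{Y} proved the de Jong--Debarre conjecture; see Remark \ref{Yu}. In section \ref{chains} we apply it to chains of lines. In section \ref{degen} we degenerate formal solutions to such chains. Chains of lines are a standard tool in genus $0$, see \cite{HRS}, and our degeneration comes from the familiar one of a rational normal curve by convex weights \cite{St}. It discards a bounded number of the equations of $Z_L$. We make up for this loss by showing that the codimension of the obstructed sections grows with $e$.

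Two statements of general position are postponed to the Appendix (section \ref{appendix}).

\section{Notation and conventions}\label{notation}

The ground field $\kk$ is algebraically closed of characteristic $0$. We keep the notation \eqref{numbers}, put $N=n+1$, and fix a vector space $U$ of dimension $N$ with $\PP^n=P(U)$. Vector spaces are also regarded as affine spaces. A \emph{cone} is a nonempty closed subset stable under scalar multiplication.

If $X$ is defined by forms $f_1,\dots,f_r$ on $U$, then $\widehat X\subset U$ is its affine cone. We write $df_s(a)(b)$ for the differential of $f_s$ at $a$ evaluated on $b$. The \emph{polars} $f_{s,j}$ are defined by
$$
f_s(a+tb)=\sum_{j=0}^{d_s}f_{s,j}(a,b)\,t^j .
$$
Equations containing the variable $t$ are understood to hold identically in $t$.

Note that $\iota=m+1-(d-r)\le m$. The inequality $n\ge2d-r+1$ is equivalent to
\begin{equation}\label{range}
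2\iota\ge m+3,
\end{equation}
and it implies $\iota\ge3$. We assume \eqref{range} everywhere, except in subsections \ref{optimal}, \ref{swap} and \ref{linear}.

\section{Some generalities on sections. Scheme $Z_L$}\label{general}

Fix a fibration $\pi:\cX\to C$ given by forms \eqref{forms}. For a line bundle $L$ of degree $e$, let $Z_L$ be the scheme-theoretic fibre over $0$ of the map
\begin{equation}\label{ZL}
H^0(\cE\otimes L)\to\bigoplus_s H^0(L^{d_s}\otimes A_s),\qquad\varphi\mapsto(F_s(\varphi))_s.
\end{equation}
Let $Z_L^\circ\subset Z_L$ be the open subset of nowhere vanishing $\varphi$. Then $Z_L^\circ/\mathbb{G}_m$ is the fibre of the Abel map over $L$. Put
$$
\chi(e)=\chi(\cE\otimes L)-\sum_s\chi(L^{d_s}\otimes A_s)
=\iota e+(m+1)(1-g)+\deg\cE-\sum_s\deg A_s .
$$

Choose once and for all a line bundle $L_0$ and an injection of sheaves
\begin{equation}\label{inj}
\cE\hookrightarrow U\otimes L_0 .
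\end{equation}
It is an isomorphism outside a finite set. Choose $e_1$ so that for $\deg L\ge e_1$ the bundles $\cE\otimes L$ and $L^{d_s}\otimes A_s$ have no $H^1$, and $\deg(L\otimes L_0)\ge2g$. Counting the equations in \eqref{ZL}, we find that
\begin{equation}\label{lower}
\dim_\varphi Z_L\ge\chi(e)\quad\text{for all }\varphi\in Z_L,\qquad e\ge e_1.
\end{equation}

We refer to $\cX=X\times C$, with $\cE$, $A_s$ and $L_0$ trivial and $e_1=2g$, as the \emph{constant case}. In this case $\Sec_e(\cX)=\Mor_e(C,X)$.

Since $\cX$ is smooth, $\pi$ is smooth along each of its sections. Hence for $\varphi\in Z_L^\circ$ the Jacobian of the forms $F_s$ has rank $r$ at every point of $C$, and we get an exact sequence of vector bundles
$$
0\to T_\varphi\to\cE\otimes L\xrightarrow{dF(\varphi)}\bigoplus_sL^{d_s}\otimes A_s\to0 .
$$
Here $T_\varphi$ has rank $m+1$ and Euler characteristic $\chi(e)$. Define the closed subset of \emph{obstructed} points
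$$
O_L=\{\varphi\in Z_L^\circ\mid H^1(T_\varphi)\ne0\}\subset Z_L^\circ .
$$

\begin{lemma}\label{obstr}
Let $\deg L=e\ge e_1$.

(i) $Z_L$ is smooth of dimension $\chi(e)$ at each point of $Z_L^\circ\smallsetminus O_L$.

(ii) For $\varphi\in O_L$, any point $P\in C$ and any integer $u\ge0$,
$$
h^0(T_\varphi(-uP))\ge\chi(e)-(m+1)u+(u+1-g).
$$
\end{lemma}

\begin{proof}
(i) The differential of \eqref{ZL} at $\varphi$ is $H^0(dF(\varphi))$. It is surjective when $H^1(T_\varphi)=0$.

(ii) By Serre duality there is a nonzero homomorphism $T_\varphi\to\omega_C$. Multiplying it by sections of $\cO_C(uP)$, we get $h^1(T_\varphi(-uP))\ge h^0(\cO_C(uP))\ge u+1-g$. Now apply Riemann--Roch.
\end{proof}

\section{Formal solutions. Reduction to a local estimate. Proof of the main theorems}\label{reduction}

\subsection{An estimate for formal solutions}\label{formal}
Let $X=\{f_1=\dots=f_r=0\}\subset P(U)$ be a smooth complete intersection satisfying \eqref{range}. Let $F_s$ be forms of degree $d_s$ on $U$ with coefficients in $\kk[[t]]$, such that $F_s\equiv f_s\bmod t$. Take $l\ge0$ and power series
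$$
\sigma_0,\dots,\sigma_l\in\kk[[t]],\qquad\sigma_i\equiv t^i\bmod t^{i+1},
$$
and put
$$
u=\lfloor l/3\rfloor,\qquad H=\langle\sigma_0,\dots,\sigma_l\rangle,\qquad H'=\langle\sigma_u,\dots,\sigma_l\rangle .
$$
For $\varphi\in U\otimes H$ define the vector space
$$
S(\varphi)=\{\psi\in U\otimes H'\mid dF_s(\varphi)(\psi)=0,\ s=1,\dots,r\}.
$$

\begin{theorem}\label{local}
Let $\cZ\subset U\otimes H$ be an irreducible cone on which $F_1(\varphi)=\dots=F_r(\varphi)=0$, and put $\varepsilon=m+1+\iota l-\dim\cZ$. Then

(i) $\varepsilon\ge0$;

(ii) $\dim S(\varphi)\le(3\iota-m-1)u+4N\varepsilon+3N$ for a general $\varphi\in\cZ$.
\end{theorem}

This theorem is proved in sections \ref{corr}--\ref{degen}. We first draw its consequences.

\subsection{Dimensions of $Z_L$ and $O_L$}

\begin{proposition}\label{dims}
There are constants $c_1,c_2\ge0$, independent of $L$ and of $e=\deg L$, such that

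(i) $\dim Z_L\le\chi(e)+c_1$ whenever $Z_L$ has a nonzero point;

(ii) every component of $O_L$ has dimension at most $\chi(e)-\frac e{12N}+c_2$ if $e\ge e_1$.

\noindent In the constant case one may take $c_1=(m+1)g$ and $c_2=dg+1$.
\end{proposition}

\begin{proof}
We may assume that $H=H^0(L\otimes L_0)$ is nonzero. Put $l=\dim H-1$. At a general point $P\in C$ the fibre $X$ of $\pi$ is smooth of dimension $m$, the map \eqref{inj} is an isomorphism, and the vanishing orders of elements of $H$ are $0,1,\dots,l$. Choose a local parameter $t$ at $P$ and local trivializations of $L$, $L_0$ and the $A_s$. This puts us in the situation of subsection \ref{formal}, with $Z_L\subset U\otimes H$.

(i) Theorem \ref{local}(i), applied to each component of $Z_L$, gives
$$
\dim Z_L\le m+1+\iota l\le m+1+\iota(e+\deg L_0).
$$
The right-hand side differs from $\chi(e)$ by a constant, which is $(m+1)g$ in the constant case.

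(ii) Now $l=e+\deg L_0-g$, so the number $c=m+1+\iota l-\chi(e)$ does not depend on $e$. Let $\cZ$ be the closure of a component of $O_L$. It is a cone, and
$$
\chi(e)-\dim\cZ=\varepsilon-c .
$$
For a general $\varphi\in\cZ$ we have $H^0(T_\varphi(-uP))\subset S(\varphi)$. Compare Lemma \ref{obstr}(ii) with Theorem \ref{local}(ii), using $\chi(e)\ge m+1+3\iota u-c$. The result is
$$
u+m+2-g-c\le4N\varepsilon+3N .
$$
Since $u\ge(l-2)/3$, it follows that
$$
\chi(e)-\dim\cZ\ge\frac{l/3-g-c}{4N}-\frac34-c .
$$
This proves (ii). In the constant case $l=e-g$ and $c=(d-r)g$, with $d-r+4/3\le N$. The last expression is then at least $\frac e{12N}-\frac g4-\frac34-(d-r)g\ge\frac e{12N}-dg-1$.
\end{proof}

\subsection{Proof of Theorems \ref{fibr} and \ref{main}(i)}
Fix an integer $j_0\ge c_1/2$, and let $e$ satisfy
\begin{equation}\label{elarge}
e-j_0\ge\max\{e_1,\,12N(c_2+2)\},\qquad\chi(e)\ge2 .
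\end{equation}
In the constant case take $j_0=Ng$. Then \eqref{elarge} holds for $e\ge13N(dg+3)$.

Let $\deg L=e$. We claim that the complement of $Z_L^\circ\smallsetminus O_L$ in $Z_L$ has dimension at most $\chi(e)-2$. This complement consists of the origin, of $O_L$, and of the sets
$$
Z_L^{(j)}=\{\varphi\in Z_L\smallsetminus\{0\}\mid\text{the divisor of zeros of $\varphi$ has degree }j\},\qquad j\ge1 .
$$
For the origin and for $O_L$ the claim follows from \eqref{elarge} and Proposition \ref{dims}(ii). The set $Z_L^{(j)}$ is the union of the sets $Z^\circ_{L(-D)}$, where $D$ runs through the $j$-dimensional family of effective divisors of degree $j$. If $j\le j_0$, then Lemma \ref{obstr}(i) and Proposition \ref{dims}(ii) give $\dim Z^\circ_{L(-D)}\le\chi(e-j)$. As $\iota\ge3$, we obtain
$$
\dim Z_L^{(j)}\le\chi(e)-(\iota-1)j\le\chi(e)-2 .
$$
If $j>j_0$, then by Proposition \ref{dims}(i) the set $Z_L^{(j)}$ is empty or
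$$
\dim Z_L^{(j)}\le\chi(e)-(\iota-1)j+c_1\le\chi(e)-2 .
$$
This proves the claim.

In view of \eqref{lower} and Lemma \ref{obstr}(i), the scheme $Z_L$ is a complete intersection of dimension $\chi(e)$ which is smooth in codimension $1$. By Serre's criterion it is normal. Being a cone, it is connected, and therefore irreducible. Its open subset $Z_L^\circ$ is nonempty by the claim. Thus every fibre of the Abel map is irreducible and normal of dimension $\chi(e)-1$.

The sections of $P(\cE)\to C$ of degree $e$ form an open subset of a projective bundle over $\Pic^e(C)$. In this smooth variety $\Sec_e(\cX)$ is the zero scheme of a section of a vector bundle of rank $\sum_s\chi(L^{d_s}\otimes A_s)$. By the dimension of the fibres, the codimension of $\Sec_e(\cX)$ equals this rank. So $\Sec_e(\cX)$ is a local complete intersection of dimension $\chi(e)-1+g$. In particular it is Cohen--Macaulay, and the Abel map, having equidimensional fibres and a smooth target, is flat. The base and all fibres of this flat map are irreducible and normal, hence so is $\Sec_e(\cX)$. Its singular points are singular points of fibres, so Proposition \ref{dims}(ii) bounds their codimension as stated. \qed

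\subsection{Proof of Theorem \ref{main}(ii)}\label{optimal}
Here $m\ge2$ and $2\iota\le m+2$. Put $k=\lfloor m/2\rfloor$, so that $k\ge1$ and $\iota\le k+1$. By Lemma \ref{contains} there is a smooth $X$ of the given type which contains a linear space $\Lambda\simeq\PP^k$. For $g\ge1$ and $e\ge2g$, the closed subscheme $\Mor_e(C,\Lambda)$ of $\Mor_e(C,X)$ is nonempty of dimension $(k+1)e+k(1-g)$. This exceeds \eqref{expdim} by
$$
(k+1-\iota)e+(m-k)(g-1)\ge0 .
$$
Suppose that $\Mor_e(C,X)$ is irreducible of the expected dimension. Then $\iota=k+1\ge2$, and every map of degree $e$ has its image in $\Lambda$. However, the lines on $X$ through a given point are cut out by $d\le n-1$ equations in $\PP^{n-1}$. So $X$ contains a line not lying in $\Lambda$, and $C$ maps onto this line with degree $e$. This is a contradiction. \qed

\section{Correspondences on which the polars vanish. Beginning of the proof of Theorem \ref{local}}\label{corr}

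From now on $X=\{f_1=\dots=f_r=0\}$ is a fixed smooth complete intersection.

\subsection{A bound for the dimension of a correspondence}\label{swap}

\begin{proposition}\label{keyprop}
Let $\Gamma\subset X\times X$ be an irreducible closed subvariety on which all the polars $f_{s,j}$ vanish, and let $y_1,y_2$ be the dimensions of its two projections to $X$. If $\dim\Gamma\ge m+1$, then
$$
\dim\Gamma\le y_1+y_2-(d-r).
$$
\end{proposition}

\begin{remark}\label{Yu}
Suppose that $r=1$ and that $\Gamma$ consists of the pairs of points on the lines of a complete irreducible family of dimension $\mu$, sweeping out a variety of dimension $y$. Then the proposition reads $\mu\le\max\{2y-d-1,\,n-3\}$, which is the main theorem of \cite{Y}. We need arbitrary correspondences and arbitrary $r$, and give a full proof. The polynomial $B_0$ used in it is an analogue of the generating function of the holomorphic Lefschetz numbers of \cite{AB}.
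\end{remark}

\begin{proof}[Proof of Proposition \ref{keyprop}]
Put $c=2m-\dim\Gamma\le m-1$. We use cycle classes in the Hodge cohomology $\bigoplus_iH^i(D,\Omega^i_D)$ of smooth quasiprojective varieties $D$. They are compatible with products and pull-backs. Let $h$ be the hyperplane class of $X$, and let $h_1,h_2$ be the two hyperplane classes on subvarieties of $X\times\PP^n$. Let $\Delta\simeq X$ be the diagonal of $X\times X$.

\emph{Step 1: a twisted restriction to $\Delta$.} Let $D\subset X\times\PP^n$ be smooth and locally closed, with
\begin{equation}\label{tangent}
\Delta\subset D,\qquad T_X\oplus T_X\subset T_D|_\Delta .
\end{equation}
For $(p,q)\in\kk^2$, the bundle map $T_X\to T_D|_\Delta$, $v\mapsto(pv,qv)$, induces a homomorphism of exterior algebras $\Omega^\bullet_D|_\Delta\to\Omega^\bullet_X$. Hence it induces a ring homomorphism
$$
\theta=\theta_{p,q}:\bigoplus_iH^i(D,\Omega^i_D)\to\bigoplus_iH^i(X,\Omega^i_X).
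$$
In degree $i$ it is a homogeneous polynomial of degree $i$ in $(p,q)$. It commutes with restriction to a smaller $D$ satisfying \eqref{tangent}, and
$$
\theta(h_1)=ph,\qquad\theta(h_2)=qh .
$$

\emph{Step 2: the case $D=X\times X$.} Put $B_0(p,q)=\int_X\theta([\Gamma])\,h^{m-c}$. By the K\"unneth formula, $[\Gamma]$ is a sum of products $\alpha\otimes\beta$ of bihomogeneous classes. Since $2c<2m$, in each product one factor has total degree less than $m$. By the Lefschetz hyperplane theorem this factor is a multiple of a power of $h$. Therefore $\alpha\in H^a(\Omega^a_X)$ and $\beta\in H^{c-a}(\Omega_X^{c-a})$ for some $a$, and
$$
\theta(\alpha\otimes\beta)=p^aq^{c-a}\alpha\beta,\qquad
\deg X\int_X\alpha\beta h^{m-c}=\int_X\alpha h^{m-a}\int_X\beta h^{m-c+a}.
$$
Summing up, we get
$$
\deg X\cdot B_0(p,q)=\sum_{a=0}^cp^aq^{c-a}\int_\Gamma h_1^{m-a}h_2^{m-c+a}.
$$
These coefficients are not all zero, because $h_1+h_2$ is ample. A coefficient vanishes if $m-a>y_1$ or $m-c+a>y_2$. Thus $B_0$ is a nonzero form of degree $c$, and
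\begin{equation}\label{div1}
p^{m-y_1}q^{m-y_2}\ \text{ divides }B_0 .
\end{equation}

\emph{Step 3: exchanging the equations.} Choose integers $1\le j_s\le d_s$ for $s=1,\dots,r$. For $0\le k\le r$ define $D_k\subset X\times\PP^n$, with coordinates $(a,b)$, by
$$
f_{s,j_s}(a,b)=0\quad(s\le k),\qquad f_s(b)=0\quad(s>k).
$$
For $k\ge1$ define $E_k$ by omitting the $k$-th of these equations. Then $D_0=X\times X$, and $E_k$ contains both $D_{k-1}$ and $D_k$. All these schemes contain $\Gamma$. They also contain $\Delta$, since $f_{s,j}(x,x)=\binom{d_s}jf_s(x)$. At a point $(x,x)\in\Delta$ the differential of $f_{s,j}$ is
$$
\binom{d_s-1}{j}df_s(x)(da)+\binom{d_s-1}{j-1}df_s(x)(db).
$$
Its first term vanishes on $X\times\PP^n$, and for $j\ge1$ the second binomial coefficient is nonzero. So, after intersecting with a suitable open neighbourhood of $\Delta$, we may assume that the $D_k$ are smooth of dimension $2m$, that the $E_k$ are smooth of dimension $2m+1$, and that all of them satisfy \eqref{tangent}.

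Let $\gamma_k\in H^c(D_k,\Omega^c)$ and $\eta_k\in H^{c+1}(E_k,\Omega^{c+1})$ be the classes of the part of $\Gamma$ lying in this neighbourhood. Put
$$
B_k(p,q)=\int_X\theta(\gamma_k)\,h^{m-c}\in\kk[p,q];
$$
for $k=0$ this agrees with Step 2. The divisors $D_{k-1}$ and $D_k$ on $E_k$ have classes $d_kh_2$ and $(d_k-j_k)h_1+j_kh_2$. The self-intersection formula \cite[Proposition 2.6(c)]{F} gives
$$
\eta_k|_{D_{k-1}}=d_kh_2\,\gamma_{k-1},\qquad\eta_k|_{D_k}=\big((d_k-j_k)h_1+j_kh_2\big)\gamma_k .
$$
Under $\theta$ both left-hand sides become $\theta(\eta_k)$. Multiply by $h^{m-c-1}$, which is possible because $c\le m-1$, and integrate:
$$
d_kq\,B_{k-1}=\big((d_k-j_k)p+j_kq\big)B_k,\qquad k=1,\dots,r .
$$
Consequently $\prod_s\big((d_s-j_s)p+j_sq\big)$ divides $q^rB_0$, for every choice of the $j_s$.

\emph{Step 4: counting factors.} Consider the $d-r$ linear forms $(d_s-j)p+jq$, where $1\le s\le r$ and $1\le j\le d_s-1$. None is proportional to $p$ or to $q$, and for a fixed $s$ no two are proportional to each other. Hence all the forms in one proportionality class can be included in a single choice of the $j_s$. By Step 3 the product of all $d-r$ forms divides $B_0$. Together with \eqref{div1} this gives $c\ge(m-y_1)+(m-y_2)+(d-r)$, which is the assertion.
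\end{proof}

\subsection{Pairs of vectors}
Let $\Ch_1\subset\widehat X\times\widehat X$ be the set of pairs $(a_0,a_1)$ such that $f_s(a_0+ta_1)=0$ for all $s$. The vectors are allowed to be proportional or zero.

\begin{corollary}\label{edge}
Let $V\subset\Ch_1$ be an irreducible closed subset, stable under separate rescaling of $a_0$ and $a_1$. Let $Y_0,Y_1\subset\widehat X$ be the closures of its projections. Then
$$
\dim V-\tfrac12(\dim Y_0+\dim Y_1)\le\iota .
$$
If equality holds, then $Y_0=Y_1=\widehat X$ and a general pair in $V$ is linearly independent.
\end{corollary}

\begin{proof}
Since $V\subset Y_0\times Y_1$, the left-hand side is at most $\frac12\dim V$. If $\dim V\le m+2$, this is less than $\iota$ by \eqref{range}.

Let $\dim V\ge m+3$. The dependent pairs in $\widehat X\times\widehat X$ form a set of dimension $m+2$, so a general pair in $V$ is independent. Thus $V$ defines a subvariety $\Gamma\subset X\times X$ of dimension $\dim V-2\ge m+1$. Proposition \ref{keyprop} gives $\dim V\le\dim Y_0+\dim Y_1-(d-r)$. Hence the left-hand side is at most
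$$
\tfrac12(\dim Y_0+\dim Y_1)-(d-r)\le m+1-(d-r)=\iota,
$$
and equality forces $\dim Y_0=\dim Y_1=m+1$.
\end{proof}

\section{Chains of lines. Good and bad blocks}\label{chains}

For $l\ge0$ define the set of \emph{chains}
$$
\Ch_l=\{(a_0,\dots,a_l)\in\widehat X^{\,l+1}\mid(a_{i-1},a_i)\in\Ch_1,\ i=1,\dots,l\}.
$$
The torus $\mathbb{G}_m^{l+1}$ acts on it by rescaling the vectors. Let $G_l\subset\Ch_l$ be the open subset where each pair $(a_{i-1},a_i)$ is independent and spans a free line of $X$. Recall that every line on $X$ through a general point is free \cite[II.3.11]{K}.

To a chain $a=(a_0,\dots,a_3)\in\Ch_3$ we attach the vector space $K(a)$ of all pairs $(b_1,b_2)\in U^2$ such that, for all $s$,
\begin{equation}\label{K}
\begin{gathered}
df_s(a_0+ta_1)(b_1)=0,\qquad df_s(a_1+ta_2)(b_1+tb_2)=0,\\
df_s(a_2+ta_3)(b_2)=0 .
\end{gathered}
\end{equation}
Call $a$ \emph{good} if $\dim K(a)\le3\iota-m-1$, and \emph{bad} otherwise. The bad chains form a closed subset of $\Ch_3$. It is stable under the torus, as one sees by rescaling $b_i$ together with $a_i$. The next statement is proved in the Appendix.

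\begin{proposition}\label{free}
The set $G_3$ is irreducible of dimension $m+1+3\iota$, and its general point is good.
\end{proposition}

By the \emph{blocks} of a chain $(a_0,\dots,a_l)$ we mean its $u=\lfloor l/3\rfloor$ subchains $(a_{3i-3},\dots,a_{3i})$, $1\le i\le u$.

\begin{proposition}\label{count}
Let $V\subset\Ch_l$ be an irreducible closed subset whose general point has $\beta$ bad blocks. Then
$$
\dim V\le m+1+\iota l-\beta/2 .
$$
\end{proposition}

\begin{proof}
Replacing $V$ by the closure of $\mathbb{G}_m^{l+1}\cdot V$, we may assume that it is stable under the torus. For $i\le j$ let $V_{ij}$ be the closure of its image under the projection to $(a_i,\dots,a_j)$, and put
$$
\delta(i,j)=\dim V_{ij}-\tfrac12(\dim V_{ii}+\dim V_{jj})\in\tfrac12\mathbb{Z}.
$$
For $i\le j\le k$, the transcendence degree of $\kk(V_{ik})$ over $\kk(V_{ij})$ is at most that of $\kk(V_{jk})$ over $\kk(V_{jj})$. This means that
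\begin{equation}\label{subadd}
\delta(i,k)\le\delta(i,j)+\delta(j,k).
\end{equation}
By Corollary \ref{edge} we have $\delta(i,i+1)\le\iota$, and so $\delta(i,i+3)\le3\iota$.

Suppose that $\delta(i,i+3)=3\iota$. Then equality holds in Corollary \ref{edge} for each of the three pairs involved. Thus a general point of $V_{i,i+3}$ gives three lines, each passing through a general point of $X$, so it belongs to $G_3$. Moreover, $\dim V_{i,i+3}=m+1+3\iota$. By Proposition \ref{free}, $V_{i,i+3}$ is the closure of $G_3$, and its general point is good.

Therefore $\delta(i,i+3)\le3\iota-\frac12$ for each of the $\beta$ bad blocks. Now \eqref{subadd} gives $\delta(0,l)\le\iota l-\beta/2$, and it remains to note that $\dim V\le\delta(0,l)+m+1$.
\end{proof}

\section{Degeneration of formal solutions to chains. End of the proof of Theorem \ref{local}}\label{degen}

We return to the notation of subsection \ref{formal}. Write
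$$
\varphi=\sum_{i=0}^la_i\sigma_i,\qquad\psi=\sum_{k=0}^{l-u}b_k\sigma_{u+k},\qquad a_i,b_k\in U,
$$
and identify $U\otimes H$ with $U^{l+1}$. If $l=0$, then $\cZ\subset\widehat X$ and $\dim S(\varphi)\le N$, so the theorem holds. Let $l\ge1$.

\subsection{The limit of $\cZ$}\label{limitZ}
Choose integers $\omega_1<\dots<\omega_l<0$ and give $a_i$ the weight $w_i=\omega_1+\dots+\omega_i$, where $w_0=0$.

Fix $s$ and $0\le j\le d_sl$. The coefficient of $t^j$ in $F_s(\varphi)$ is a sum of multilinear terms in $a_{i_1},\dots,a_{i_{d_s}}$ with $i_1+\dots+i_{d_s}\le j$. The terms with sum equal to $j$ make up the coefficient of $t^j$ in $f_s(\sum a_it^i)$. Consider the nondecreasing list in which each $\omega_i$ is repeated $d_s$ times. The weight of a term is a sum of $i_1+\dots+i_{d_s}$ members of this list. All members are negative, so this weight is at least the sum of the first $j$ members. If $d_s(i-1)\le j\le d_si$, equality holds exactly when the indices have sum $j$ and all lie in $\{i-1,i\}$. The part of this least possible weight is therefore
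\begin{equation}\label{initial}
f_{s,\,j-d_s(i-1)}(a_{i-1},a_i).
\end{equation}

Let $\widetilde\cZ\subset U^{l+1}\times\mathbb{A}^1$ be the closure of
$$
\{(a,\tau)\mid\tau\ne0,\ (\tau^{w_0}a_0,\dots,\tau^{w_l}a_l)\in\cZ\}.
$$
It is irreducible of dimension $\dim\cZ+1$. Its fibre over $\tau=0$ contains the origin, so it is nonempty. Let $V$ be an irreducible component of this fibre. By the principal ideal theorem, $\dim V=\dim\cZ$. Substitute $\tau^{w_i}a_i$ for $a_i$ in the coefficients of $F_s(\varphi)$, divide by $\tau$ raised to the least possible weight, and put $\tau=0$. We see that all the forms \eqref{initial} vanish on $V$, that is, $V\subset\Ch_l$.

Let $a$ be a general point of $V$ and $\beta$ the number of its bad blocks. By Proposition \ref{count},
\begin{equation}\label{beta}
0\le\beta\le2\varepsilon .
\end{equation}
This proves part (i) of Theorem \ref{local}.

\subsection{The limit of the linear system}
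Let $\omega'_1<\dots<\omega'_{l-u}$ be those $\omega_i$ for which $3\nmid i$. Give $b_k$ the weight $w'_k=\omega'_1+\dots+\omega'_k$, and put $\kappa(i)=i-\lfloor i/3\rfloor$.

Fix $s$ and $0\le j\le d_sl-u$. The coefficient of $t^{u+j}$ in $dF_s(\varphi)(\psi)$ is a sum of multilinear terms in $a_{i_1},\dots,a_{i_{d_s-1}},b_k$ whose indices have sum at most $j$. We argue as in subsection \ref{limitZ}, now with the list in which $\omega_i$ is repeated $d_s$ times if $3\nmid i$ and $d_s-1$ times if $3\mid i$. Put $n_i=(d_s-1)i+\kappa(i)$. For $n_{i-1}\le j\le n_i$, the least possible weight is attained exactly when the indices have sum $j$, all the $i_\alpha$ lie in $\{i-1,i\}$, and $k\in\{\kappa(i-1),\kappa(i)\}$. As $j$ varies, the parts of least possible weight are thus the coefficients of the following equations, for $1\le i\le l$:
\begin{equation}\label{limit}
\begin{aligned}
df_s(a_{i-1}+ta_i)(b_{\kappa(i-1)}+tb_{\kappa(i)})&=0&&\text{if }3\nmid i,\\
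df_s(a_{i-1}+ta_i)(b_{\kappa(i)})&=0&&\text{if }3\mid i .
\end{aligned}
\end{equation}

Rescale $a_i$ and $b_k$ by $\tau^{w_i}$ and $\tau^{w'_k}$, and divide each of the coefficients just considered by the corresponding power of $\tau$. We get a linear system in the $b_k$ whose matrix is regular on $\widetilde\cZ$. For $\tau=0$ it is the system \eqref{limit}. For $\tau\ne0$ its solution space contains the rescaled space $S(\varphi)$, where $\varphi=\sum\tau^{w_i}a_i\sigma_i$. Let $S_0$ be the solution space of \eqref{limit} at the general point $a\in V$ chosen above. Since $\widetilde\cZ$ is irreducible, semicontinuity gives
\begin{equation}\label{semi}
\dim S(\varphi)\le\dim S_0\quad\text{for a general }\varphi\in\cZ .
\end{equation}

To estimate $\dim S_0$, divide the unknowns into the consecutive groups
$$
b_0;\quad(b_1,b_2);\quad\dots;\quad(b_{2u-1},b_{2u});\quad(b_{2u+1},\dots,b_{l-u}),
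$$
and filter $S_0$ by the vanishing of initial groups. The first graded piece has dimension at most $N$. The last one has dimension at most $2N$, as $l-3u\le2$. Let $1\le v\le u$. When $b_{2v-2}=0$, the equations \eqref{limit} with $i=3v-2,\,3v-1,\,3v$ become the equations \eqref{K} for the $v$-th block of $a$, in the unknowns $(b_{2v-1},b_{2v})$. So the corresponding graded piece has dimension at most $3\iota-m-1$ if this block is good, and at most $2N$ if it is bad. As $3\iota-m-1>0$, we obtain
$$
\dim S_0\le(3\iota-m-1)u+2N\beta+3N .
$$
With \eqref{beta} and \eqref{semi}, this gives part (ii) and completes the proof of Theorem \ref{local}. \qed

\section{Appendix: two statements of general position}\label{appendix}

Both arguments below are of a standard kind, and we include them for completeness.

\subsection{Proof of Proposition \ref{free}}
Let $(a_0,a_1)\in\Ch_1$ be an independent pair spanning a line $\ell$. The Euler and normal sequences identify $H^1(T_X|_\ell(-1))$ with the cokernel of
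\begin{equation}\label{freemap}
U\to\bigoplus_s\kk[t]_{\le d_s-1},\qquad b\mapsto\big(df_s(a_0+ta_1)(b)\big)_s .
\end{equation}
So $\ell$ is free exactly when \eqref{freemap} is surjective, and then its kernel has dimension $N-d=\iota$. The components of \eqref{freemap} are the differentials with respect to $a_1$ of the polars $f_{s,j}$, $j\ge1$. Hence the first projection $G_1\to\widehat X\smallsetminus\{0\}$ is smooth of relative dimension $\iota$, where $G_1$ has the scheme structure given by the polars. By symmetry the same is true of the second projection.

The lines through a general point of $X$ are all free. They are cut out by $d$ equations in $\PP^{n-1}$, and so form a smooth complete intersection of dimension $\iota-2\ge1$. Such a variety is irreducible. Thus the general fibres of both projections of $G_1$ are irreducible. Each map $G_{i+1}\to G_i$ is a base change of the first projection along a smooth morphism. By induction, $G_i$ is smooth and irreducible of dimension $m+1+i\iota$ for $i\ge1$.

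Next we show that the map $G_2\to\widehat X\times\widehat X$, $(a_0,a_1,a_2)\mapsto(a_0,a_2)$, is dominant. Take general $a_0,a_2\in\widehat X$. The equations
$$
f_{s,j}(a_0,a_1)=f_{s,j}(a_2,a_1)=0,\qquad1\le s\le r,\quad1\le j\le d_s-1,
$$
on the point $[a_1]\in X$ are $2(d-r)$ in number, and $2(d-r)\le m-1$ by \eqref{range}. So they have a solution. The line through $[a_0]$ and $[a_2]$ does not lie in $X$, because $X$ is not linear. Hence $[a_1]$ differs from both of these points. The two lines of the chain $(a_0,a_1,a_2)$ pass through general points of $X$ and are free. This proves dominance.

Let $(a_0,\dots,a_3)\in G_3$ be general. Then $(a_0,a_1,a_2)$ is general in $G_2$, and by generic smoothness the tangent space of $G_2$ at this point maps onto $T_{a_0}\widehat X\oplus T_{a_2}\widehat X$. The first two equations in \eqref{K} say that $(0,b_1,b_2)$ belongs to this tangent space. Their solutions therefore form a space of dimension $2\iota$, which is mapped onto $T_{a_2}\widehat X$ by $(b_1,b_2)\mapsto b_2$. By \eqref{freemap}, the third equation confines $b_2$ to a subspace of dimension $\iota$ in the $(m+1)$-dimensional space $T_{a_2}\widehat X$. Hence $\dim K(a)=2\iota-(m+1-\iota)=3\iota-m-1$. \qed

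\subsection{Complete intersections containing a linear space}\label{linear}

\begin{lemma}\label{contains}
Let $\Lambda\subset\PP^n$ be a linear space of dimension $k$, where $2k\le m$. Then general forms of degrees $d_1,\dots,d_r$ vanishing on $\Lambda$ define a smooth complete intersection.
\end{lemma}

\begin{proof}
Away from $\Lambda$ this is Bertini's theorem. Along $\Lambda$ the Jacobian is a general homomorphism $\cO_\Lambda(1)^{n-k}\to\bigoplus_s\cO_\Lambda(d_s)$. The bundle of such homomorphisms is globally generated. So the locus where the rank is less than $r$ is empty or has codimension $n-k-r+1=m-k+1$ in $\Lambda$. Since $m-k+1>k$, it is empty.
\end{proof}

\end{document}
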